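\documentclass{amsart}
\usepackage{amssymb}
\title{On the Edge-Degree Problem of Caccetta and H\"aggkvist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\sizeof}[1]{\left\lvert{#1}\right\rvert}
\newcommand{\dens}[1]{\left\lVert{#1}\right\rVert}
\newcommand{\eps}{\varepsilon}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{problem}[proposition]{Problem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}
\begin{abstract}
  A graph is diameter-$2$-critical if it has diameter $2$ and the
  deletion of any edge increases its diameter. How large can the
  average of $d(u) + d(v)$, taken over all edges $uv$, be in such a
  graph on $n$ vertices? Caccetta and H\"aggkvist proved the upper
  bound $6n/5$ and conjectured that the answer is $n$. Loh and Ma
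  found graphs with average $(10/9 - o(1))n$, and lowered the constant
  $6/5$ by a small unspecified amount for large $n$.

  We determine the best possible constant, by showing that the average
  is always at most $10n/9$.
\end{abstract}
\maketitle

\section{Introduction}
A graph $G$ is \emph{diameter-$2$-critical} if $G$ has diameter $2$,
while $G - e$ has diameter greater than $2$ for every edge $e$. We
always write $n$ and $m$ for the numbers of vertices and edges of $G$.
The \emph{edge-degree} of an edge $uv$ is $d(u) + d(v)$, so the
average edge-degree of $G$ is $\frac{1}{m}\sum_{v} d(v)^2$.

The Murty--Simon Conjecture states that diameter-$2$-critical graphs
have at most $n^2/4$ edges. F\"uredi~\cite{Furedi} proved it for large
$n$, and Das and Fox~\cite{DasFox} have recently proved it for all
$n$. For triangle-free graphs there is a short reason for this bound:
every edge-degree is at most $n$, so $\sum_v d(v)^2 \leq nm$, and
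convexity gives $m \leq n^2/4$.

In a diameter-$2$-critical graph, a single edge may have edge-degree
well above $n$. Such an edge lies in many triangles, however, and the
edges of these triangles can only be critical if many other pairs are
nonadjacent. One therefore expects large edge-degrees to be offset by
small ones. In 1979, Caccetta and H\"aggkvist~\cite{CH} proved that
$\sum_v d(v)^2 \leq \frac{6}{5}nm$ for all diameter-$2$-critical
graphs, and conjectured that $\frac65$ can be replaced by $1$. Loh and
Ma~\cite{LohMa} disproved the conjecture and turned to the following
problem, which was posed again by Wang, Zhang, and Zhu~\cite{WZZ}.
\begin{problem}[\cite{LohMa, WZZ}]\label{prob:CH}
  Determine the smallest constant $c$ such that
  $\sum_v d(v)^2 \leq cnm$ for every diameter-$2$-critical graph.
\end{problem}
The counterexamples of Loh and Ma show that $c \geq 10/9$. Here is a
minor variant of their construction. Let $G_k$ consist of a clique $B$
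of size $k$, an independent set $A$ of size $k$ completely joined to
$B$, a new neighbor $b'$ for each $b \in B$, a vertex $h$ adjacent to
all the vertices $b'$, and a vertex $h'$ adjacent to $h$ and to all of
$A$. This graph has diameter $2$. An edge $vb$ with $v \in A \cup B$
and $b \in B$ lies on the only path of length at most $2$ from $v$ to
$b'$, and the remaining edges lie in no triangle, so $G_k$ is
diameter-$2$-critical. We have $n = 3k+2$, $m = \frac32k^2 + O(k)$,
and $\sum_v d(v)^2 = 5k^3 + O(k^2)$, which is $(10/9 + o(1))nm$.

In the other direction, Loh and Ma proved that there is a small
constant $\delta > 0$ such that
$\sum_v d(v)^2 \leq (\frac65 - \delta)nm$ when $n$ is sufficiently
large. We know of no later improvement. In this paper, we solve
Problem~\ref{prob:CH} by showing that $c = 10/9$. The upper bound holds
for every $n$, with no error term.

The main tool resembles an argument in work of Puleo~\cite{Puleo} on a conjecture of
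Erd\H os, Gallai, and Tuza. To bound a degree sum, Puleo fixes a
maximal matching and pays for each edge $xw$ at an uncovered vertex $x$
with a non-edge from $x$ to a matched vertex. In
Section~\ref{sec:witness}, we use a similar, weighted count to
show that an edge with large edge-degree has many common neighbors
whose own edges can absorb the surplus. In Section~\ref{sec:bound}, we
move the surplus onto those edges and deduce that
$\sum_v d(v)^2 \leq \frac{10}{9}nm$.

\section{Feet and Non-Edges}\label{sec:witness}
Throughout this section and the next, $G$ is a diameter-$2$-critical
graph. Our aim in this section is to describe the common neighborhood
of an edge that lies in a triangle.

We begin with some notation. If an edge lies in a triangle, then its
endpoints are still at distance $2$ after it is deleted. Hence it lies
on the only path of length $2$ between some two nonadjacent vertices.
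That is, we can name its endpoints $u$ and $v$ so that some vertex $f$,
distinct from $u$ and not adjacent to $u$, satisfies
$N(u) \cap N(f) = \{v\}$. For each edge in a triangle we fix one such
choice, orient the edge from $u$ to $v$, and call it the \emph{arc}
$uv$. We call $f$ the \emph{foot} of the arc, and denote it by $f(uv)$.
Edges in no triangle are left unoriented. We write $N^+(u)$ and
$N^-(u)$ for the sets of out-neighbors and in-neighbors of $u$. The use
of such vertices $f$ goes back to Caccetta and H\"aggkvist~\cite{CH},
and we borrow the word ``foot'' from Loh and Ma~\cite{LohMa}. We will
repeatedly use the following restatement of the definition:
\begin{equation}\label{eq:foot}
  f(uv) \text{ is adjacent to $v$, and to no other vertex of } N(u) \cup \{u\}.
\end{equation}
In particular, distinct arcs with the same tail have distinct feet.

For $X \subseteq V(G)$, let $\dens{X} = \sizeof{X}/n$. For an edge
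$e = uv$, let
\[ C(e) = N(u) \cap N(v) \qquad\text{and}\qquad
   Y(e) = V(G) \setminus (N(u) \cup N(v)), \]
and define the \emph{excess} of $e$ by
\[ \eps(e) = \frac{d(u) + d(v)}{n} - 1 = \dens{C(e)} - \dens{Y(e)}. \]
An edge with positive excess lies in a triangle, and is therefore an
arc. When $e = uv$ is an arc, we also let
\begin{align*}
  W(e) &= N^-(u) \cap N^-(v), & q(e) &= \dens{N(v) \setminus N(u)}, \\
  S(e) &= N^+(u) \cap N(v), & s(e) &= \dens{S(e)}.
\end{align*}
Note that $q(e) > 0$, since $u \in N(v) \setminus N(u)$. By
\eqref{eq:foot},
\begin{equation}\label{eq:own}
  \text{the feet $f(uz)$ with $z \in S(e)$ are distinct vertices of $Y(e)$.}
\end{equation}
Finally, for $w \in W(e)$, let
\[ i_e(w) = \dens{C(e) \cap N^-(w)}, \qquad
   j_e(w) = \dens{C(e) \setminus N(w)}, \qquad
   \beta_e(w) = \frac{j_e(w)}{i_e(w) + j_e(w)}. \]
Since $w \in C(e) \setminus N(w)$, we have $j_e(w) > 0$, and so
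$0 < \beta_e(w) \leq 1$.

If no vertex were the foot of two arcs with different heads, then a
count of feet would give at least $\eps(e)n$ vertices of $W(e)$ with no
in-neighbor in $C(e)$. In general, many heads can share a foot, and
one remedy resembles Puleo's argument~\cite{Puleo}. Take a maximal
matching between feet and the heads of their arcs. If $xw$ is an arc
whose head is uncovered, then $f(xw)$ is matched to another head $w'$,
and $xw'$ is a non-edge by \eqref{eq:foot}. Thus every head either has
a foot to itself, or has its in-arcs paid for by non-edges. We obtain a
more convenient statement by dividing each foot evenly among its arcs,
with weights in the style of the Caro--Wei bound~\cite{Caro, Wei}.
\begin{lemma}\label{lem:match}
  For any arc $e$,
  \[ \sum_{w \in W(e)} \beta_e(w) \geq \eps(e)n. \]
\end{lemma}
\begin{proof}
  Write $e = uv$, $C = C(e)$, and $W = W(e)$. Let $F$ be the set of
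  feet of the arcs with tail in $C$ and head in $W$. By
  \eqref{eq:foot}, we have $F \subseteq Y(e)$. For $f \in F$, let $U_f$
  be the set of tails of the arcs from $C$ to $W$ with foot $f$. Each
  $x \in U_f$ is the tail of exactly one such arc, whose head is the
  only common neighbor of $x$ and $f$.

  Suppose that $w$ is the head of one of these arcs with foot $f$.
  Since $w$ is adjacent to $f$, each vertex of $U_f$ is either an
  in-neighbor of $w$ or is not adjacent to $w$. Hence
  $\dens{U_f} \leq i_e(w) + j_e(w)$, and so
  \[ \sum_{w \in W}[1 - \beta_e(w)]
     = \sum_{w \in W}\frac{i_e(w)}{i_e(w) + j_e(w)}
     \leq \sum_{w \in W}\ \sum_{x \in C \cap N^-(w)}\frac{1}{\sizeof{U_{f(xw)}}}
     = \sizeof{F}. \]
  Each $z \in C \setminus W$ is the head of an arc from $u$ or from
  $v$. The foot of such an arc lies in $Y(e)$, and its only neighbor in
  $C$ is $z$. We therefore obtain $\sizeof{C \setminus W}$ distinct
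  vertices of $Y(e)$. None of them lies in $F$, because every vertex of
  $F$ has a neighbor in $W$. Thus
  $\sizeof{F} + \sizeof{C \setminus W} \leq \sizeof{Y(e)}$, and
  \[ \sum_{w \in W}\beta_e(w) \geq \sizeof{W} - \sizeof{F}
     \geq \sizeof{C} - \sizeof{Y(e)} = \eps(e)n. \qedhere \]
\end{proof}
We will pass the surplus of an arc $uv$ to the arcs $wu$ and $wv$ with
$w \in W(uv)$. The next lemma bounds the parameters of these arcs. The
bounds become stronger when $w$ has many non-neighbors in $S(uv)$.
\begin{lemma}\label{lem:source}
  Let $e = uv$ be an arc, let $w \in W(e)$, and let
  \[ \nu = \frac{\sizeof{Y(e)} + 1}{n}, \qquad
     p = \frac{\sizeof{N(u) \setminus N(v)} - 2}{n}, \qquad
     y = \dens{S(e) \setminus N(w)}. \]
  Then the following hold:
  \begin{enumerate}
  \item[(a)] $p \geq 0$ and $2\nu + \eps(e) + p + q(e) = 1$;
  \item[(b)] $s(wu) \leq \nu - y$;
  \item[(c)] $s(wv) \leq \nu - \max\{0,\ y - q(e)\}$;
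  \item[(d)] $\eps(wu) \leq i_e(w) + p - y$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  By \eqref{eq:foot}, the vertex $f(wu)$ is adjacent to $u$, but not to
  $v$ or $w$. Hence $v$ and $f(wu)$ are distinct vertices of
  $N(u) \setminus N(v)$, and neither is an in-neighbor of $w$. This
  gives $p \geq 0$, and also
  \begin{equation}\label{eq:in}
    \dens{N^-(w) \cap N(u)} \leq i_e(w) + p.
  \end{equation}
  The identity in (a) holds because $C(e)$, $Y(e)$,
  $N(u) \setminus N(v)$, and $N(v) \setminus N(u)$ partition $V(G)$.

  Next, let
  \[ F_1 = \{f(uz) : z \in S(e) \setminus N(w)\} \qquad\text{and}\qquad
     F_2 = \{f(wz) : z \in S(wu)\}, \]
  so that $\dens{F_1} = y$ and $\dens{F_2} = s(wu)$. Every vertex of
  $F_2$ has a neighbor in $N(u) \cap N(w)$, while no vertex of $F_1$
  does, so these sets are disjoint. By \eqref{eq:foot}, every vertex of
  $F_1 \cup F_2$ other than $f(wv)$ lies in $Y(e)$. This proves (b).

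  Likewise, the feet $f(wz)$ with $z \in S(wv) \setminus \{u\}$ are
  distinct vertices of $Y(e)$, so $s(wv) \leq \nu$. Since
  $S(wv) \subseteq S(wu) \cup (N(v) \setminus N(u))$, part (b) also
  gives $s(wv) \leq \nu - y + q(e)$. This proves (c).

  Finally, \eqref{eq:foot} shows that no vertex of $F_1 \cup F_2$ is
  adjacent to $w$ or to $u$, so $\dens{Y(wu)} \geq s(wu) + y$. Every
  edge from $w$ to $C(wu)$ lies in a triangle and is therefore
  oriented, so \eqref{eq:in} gives
  $\dens{C(wu)} \leq s(wu) + i_e(w) + p$. Subtracting yields (d).
\end{proof}

\section{Bounding the Average Edge-Degree}\label{sec:bound}
The inequality $\sum_v d(v)^2 \leq \frac{10}{9}nm$ says that the
average excess of an edge is at most $1/9$. To prove it, we will give
each edge $e$ the charge $9\eps(e) - 1$, and move charge within
triangles until no edge has positive charge.

The graphs $G_k$ suggest how to do this. Up to lower-order terms, an
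edge inside $B$ has charge $2$, and an edge between $A$ and $B$ has
charge $-1$. These charges cancel if each edge $uv$ inside $B$ sends
$3/n$ to both $wu$ and $wv$ for every $w \in A$. In general, the amount
sent will depend on the receiving arc. For an arc $e$ and a real number
$i \geq 0$, let $r(e) = \max\{0,\ 6 - 9s(e)\}$, and let
\[ T(e,i) =
  \begin{cases}
    r(e)\,\dfrac{q(e)}{q(e) + \min\{i, \eps(e)\}} & \text{if $\eps(e) > 0$,} \\[2ex]
    r(e) - 3\eps(e) & \text{if $\eps(e) \leq 0$.}
  \end{cases} \]
Note that $T(e,i) \geq 0$. We use a single rule:
\begin{quote}
  For each arc $e = uv$ and each $w \in W(e)$, the arc $e$ sends
  $T(wu, i_e(w))/n$ to $wu$ and sends $T(wv, i_e(w))/n$ to $wv$.
\end{quote}
We first show that an arc with positive excess sends a large amount of
charge.
\begin{lemma}\label{lem:send}
  Let $e = uv$ be an arc with $\eps(e) > 0$, let $w \in W(e)$, and let
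  $y = \dens{S(e) \setminus N(w)}$. Then
  \[ T(wu, i_e(w)) + T(wv, i_e(w)) \geq
     \beta_e(w)\bigl[3 + 9\eps(e) + 9\max\{y, q(e)\} + 12y\bigr]. \]
\end{lemma}
\begin{proof}
  Write $i$, $j$, and $\beta$ for $i_e(w)$, $j_e(w)$, and $\beta_e(w)$,
  and let $\nu$ and $p$ be as in Lemma~\ref{lem:source}. Let $g$ be
  either of the arcs $wu$ and $wv$. Every vertex of
  $C(e) \setminus N(w)$ is adjacent to the head of $g$, so
  $q(g) \geq j$. Whatever the sign of $\eps(g)$, it follows that
  \begin{equation}\label{eq:basic}
    T(g,i) \geq r(g)\frac{j}{i+j} = \beta r(g).
  \end{equation}

  We claim that also
  \begin{equation}\label{eq:bonus}
    T(wu,i) \geq \beta\bigl[r(wu) + 3(y - p)\bigr].
  \end{equation}
  Let $\eta = y - p$ and $r = r(wu)$. By \eqref{eq:basic}, we may
  assume that $\eta > 0$. Lemma~\ref{lem:source}(a) gives $\nu < 1/2$
  and $i + j \leq \dens{C(e)} \leq \nu + \eps(e) \leq 1 - \nu$. Hence,
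  by Lemma~\ref{lem:source}(b),
  \[ r \geq 6 - 9\nu \geq 3(1 - \nu) \geq 3(i+j). \]
  By Lemma~\ref{lem:source}(d), we have $\eps(wu) \leq i - \eta$. If
  $\eps(wu) > 0$, then $i - \eta > 0$ and
  \[ T(wu,i) \geq \frac{rj}{i + j - \eta}
     \geq \beta r\left(1 + \frac{\eta}{i+j}\right)
     \geq \beta(r + 3\eta). \]
  If $\eps(wu) \leq 0$, then $T(wu,i)$ is at least $r + 3(\eta - i)$
  and also at least $r$. Since $(1-\beta)r = ir/(i+j) \geq 3i$, we
  obtain
  \[ T(wu,i) \geq \beta(r + 3\eta - 3i) + (1 - \beta)r
     \geq \beta(r + 3\eta). \]
  This proves \eqref{eq:bonus}.

  Now add \eqref{eq:bonus} to the case $g = wv$ of \eqref{eq:basic}. By
  parts (b), (c), and (a) of Lemma~\ref{lem:source},
  \begin{align*}
    r(wu) + r(wv) + 3(y-p)
    &\geq 12 - 18\nu + 9\max\{0,\ y - q(e)\} + 12y - 3p \\
    &= 3 + 9\eps(e) + 9\max\{y, q(e)\} + 12y + 6p.
  \end{align*}
  As $p \geq 0$, the lemma follows.
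\end{proof}
An arc with positive excess may receive charge as well. To compare what
it receives with what it sends, we need an elementary inequality.
\begin{lemma}\label{lem:ineq}
  If $\eps > 0$, $q \geq 0$, and $0 \leq y \leq s \leq 2/3$, then
  \[ 3 + 9\eps + 9\max\{y,q\} + 12y + \frac{(6-9s)(s-y)}{\eps + q}
     \geq 9 - \frac{(1-3s)^2}{\eps}. \]
\end{lemma}
\begin{proof}
  Replacing $q$ by $\max\{y,q\}$ does not increase the left side, so we
  may assume that $q \geq y$. Let $D = \eps + q$, $a = 1 - 3D$, and
  $b = 1 - 3s$, so that $6 - 9s = 3(1+b)$ and $(6-9s)s = 1 - b^2$.
  Subtracting the right side from the left side and multiplying by $D$,
  we obtain
  \[ 9D^2 - 6D + 12yD + 1 - b^2 - 3(1+b)y + \frac{b^2D}{\eps}
     = a^2 - 3ay + \frac{b^2q}{\eps} - 3by + 3yD. \]
  Since $q \geq y$, this is at least
  \[ \left(a - \frac{3y}{2}\right)^2
     + \frac{y}{\eps}\left(b - \frac{3\eps}{2}\right)^2
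     + 3y\left(D - \frac34(y + \eps)\right), \]
  and all three terms are nonnegative.
\end{proof}
\begin{theorem}\label{thm:main}
  For any diameter-$2$-critical graph $G$ with $n$ vertices and $m$
  edges,
  \[ \sum_{v \in V(G)}d(v)^2 \leq \frac{10}{9}nm. \]
  The constant $10/9$ cannot be lowered, even if $n$ is required to be
  large.
\end{theorem}
\begin{proof}
  The graphs $G_k$ prove the second claim. For the first, give each
  edge $e$ the charge $9\eps(e) - 1$. The total charge is
  $\frac{9}{n}\sum_v d(v)^2 - 10m$, so it suffices to show that every
  edge has nonpositive charge after the rule is applied. An edge in no
  triangle has nonpositive excess and is unaffected by the rule, so we
  need only consider arcs.

  Let $e = uv$ be an arc, and write $\eps$, $q$, $r$, $s$, $S$, and $W$
  for $\eps(e)$, $q(e)$, $r(e)$, $s(e)$, $S(e)$, and $W(e)$. An arc $g$
  sends charge to $e$ exactly when $v$ is an endpoint of $g$ and
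  $u \in W(g)$. These are the arcs joining $v$ to a vertex $z \in S$,
  in either direction. Thus the charge received by $e$ is
  \[ R = \frac1n\sum_{z \in S}T(e, i_z), \qquad\text{where }
     i_z = \dens{N^-(u) \cap N(v) \cap N(z)}. \]
  If $\eps \leq 0$, then $R = s(r - 3\eps) \leq 1 - 3\eps$, since
  $s(6-9s) \leq 1$ and $s \leq 1$. In this case the final charge of $e$
  is at most $6\eps \leq 0$.
  \medskip

  Now suppose that $\eps > 0$. By \eqref{eq:own}, we have
  $s \leq \dens{Y(e)} < 1/2$, so $r = 6 - 9s$. By
  Lemma~\ref{lem:match}, we can choose weights $\gamma_w$ for
  $w \in W$ such that
  \[ 0 \leq \gamma_w \leq \beta_e(w) \qquad\text{and}\qquad
     \sum_{w \in W}\gamma_w = \eps n. \]
  Let $z \in S$. Each vertex of $W \cap N(z)$ is counted by $i_z$ and
  has weight at most $1$, so
  \[ \min\{i_z, \eps\} \geq \frac1n\sum_{w \in W \cap N(z)}\gamma_w. \]
  Since $q/(q+x) \leq 1 - x/(\eps + q)$ for $0 \leq x \leq \eps$, it
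  follows that
  \[ T(e,i_z) \leq r - \frac{r}{(\eps + q)n}\sum_{w \in W \cap N(z)}\gamma_w. \]
  Let $y_w = \dens{S \setminus N(w)}$, so that $w$ has $(s - y_w)n$
  neighbors in $S$. Summing over $z \in S$ gives
  \begin{equation}\label{eq:received}
    R \leq rs - \frac1n\sum_{w \in W}\gamma_w\,\frac{r(s - y_w)}{\eps + q}.
  \end{equation}
  On the other hand, by Lemma~\ref{lem:send}, the charge sent by $e$ is
  at least
  \begin{equation}\label{eq:sent}
    \frac1n\sum_{w \in W}\gamma_w\bigl[3 + 9\eps + 9\max\{y_w, q\} + 12y_w\bigr].
  \end{equation}
  Using \eqref{eq:received}, \eqref{eq:sent}, and the identity
  $1 - rs = (1-3s)^2$, we see that the final charge of $e$ is at most
  \[ 9\eps - (1-3s)^2 - \frac1n\sum_{w \in W}\gamma_w
     \left[3 + 9\eps + 9\max\{y_w, q\} + 12y_w
       + \frac{r(s - y_w)}{\eps + q}\right]. \]
  By Lemma~\ref{lem:ineq}, each bracket is at least
  $9 - (1-3s)^2/\eps$. The weights $\gamma_w$ sum to $\eps n$, so the
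  final charge of $e$ is at most $0$.
\end{proof}
Theorem~\ref{thm:main} does not describe the graphs that come close to
the bound. Every such graph that we know of agrees with $G_k$ apart
from $o(n)$ vertices and $o(n^2)$ edges. We expect that there are no
others, but we have not proved this.
\begin{conjecture}
  For every $\delta > 0$ there is $\eta > 0$ such that the following
  holds for all large $n$. If $G$ is an $n$-vertex
  diameter-$2$-critical graph with average edge-degree at least
  $(10/9 - \eta)n$, then $G$ can be turned into
  $G_{\lfloor (n-2)/3 \rfloor}$, together with at most two isolated
  vertices, by adding and deleting at most $\delta n^2$ edges.
\end{conjecture}

\end{document}
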